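\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\def\ve{\varepsilon}
\def\sums{\sideset{}{^*}\sum}

\begin{document}
\title{Prescribing one eighth of the binary digits of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected asymptotic formula for the primes $p<2^n$ with up to $n/8$ binary digits prescribed in arbitrary positions. The result is unconditional. The proof combines a sharp $\ell^{3/2}$ bound for the Fourier coefficients of the digit condition with two bilinear estimates, one governed by the $L^2$ norm and the other by the Fourier $L^1$ norm.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Summary}

Write $x=\sum_j x_j2^j$ for the binary expansion of $x$.

\begin{theorem}
Let $N=2^n$, and let $A\subset\{1,\dots,n-1\}$ satisfy
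\begin{equation}\label{range}
r=|A|\le n/8 .
\end{equation}
Choose $\delta_j\in\{0,1\}$ for $j\in A$, and put $\mathcal S=\{0\le x<N: x_j=\delta_j\text{ for } j\in A\}$. Then, with an absolute implied constant,
\begin{equation}\label{main}
\sum_{x\in\mathcal S}\Lambda(x)=2^{-r}N\big(1+O(n^{-1/4})\big).
\end{equation}
The number of primes in $\mathcal S$ is $(1+o(1))\sum_{x\in \mathcal S,\,x\ge2}1/\log x$.
\end{theorem}

If the top digit is prescribed to be $1$, the last quantity is $(1+o(1))2^{-r}N/\log N$. The constant in \eqref{main} is ineffective, because we use Siegel's theorem.

Harman and K\'atai \cite{HK} allowed $r<c\sqrt n/\log n$. Bourgain reached $r<c(n/\log n)^{4/7}$ in \cite{B1}, and $r<cn$ for an unspecified $c>0$ in \cite{B2}. Swaenepoel \cite{S} treated all bases and made $c$ explicit; in base $2$ her value is about $0.002$. One would like to have the range $r\le(\frac12-\ve)n$, which the generalized Riemann hypothesis gives when the prescribed positions lie at the two ends. We do not reach it. Nor do we reach the proportion $\frac14-\ve$ obtained by Ha \cite{Ha} for polynomials over a large finite field. Only classical results on zeros of $L$-functions are used below.

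In \cite{B1,B2,S} the minor arcs are handled by multiplying Vinogradov's pointwise bound by the Fourier $L^1$ norm of the digit condition. We use no pointwise bound for the exponential sum over primes. Instead we split $2^r1_{\mathcal S}$ into pieces which still factor over short blocks of digits. If a piece has squared $L^2$ norm $N^u$ and Fourier $L^1$ norm $N^v$, then $u+v<0.361$ (\S1), so the two norms cannot both be large. A bilinear sum with one variable of size $N^\lambda$ is then estimated in either of the ranges
\[
2u\le\lambda\le\frac{1-3u}2\quad(\S4),\qquad\qquad v+\frac u2\le \lambda\le 1-2v\quad(\S5).
\]
The first estimate starts from the digit truncation of Mauduit and Rivat \cite{MR}. The second adapts Maynard's lattice point argument \cite{Ma}. Both leave out a set of arcs larger than the major arcs of \S2, and in \S3 we dispose of the excess by using the product structure once more. In \S6 we check that every term of Heath-Brown's identity is covered.

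\section{Minor Arcs Contribution}

Fix a sufficiently small absolute constant $\ve>0$. We write $X\lesssim Y$ for $X\ll N^{O(\ve)}Y$. A quantity is \emph{negligible} if it is $O(N^{-B})$ for every $B$, and such errors are dropped without comment.

Split $\mathcal S$ according to the number $n'$ of digits of $x$. The classes in which more than $\ve n$ of the positions $j\ge n'$ are free contain at most $2^{-r}N^{1-\ve}$ integers in all. Every other class is a set of the same kind, with $n'\ge n/2$ and at most $(n'+\ve n)/8+1$ prescribed digits. We may also discard the even integers. After a change of notation we therefore assume
\[
0,\,n-1\in A,\qquad \delta_0=\delta_{n-1}=1,\qquad r=|A|\le(\tfrac18+\ve)n,
\]
and we let $\Lambda$ vanish on even integers. Put $f=2^r1_{\mathcal S}$ and $\langle c,h\rangle=N^{-1}\sum_xc(x)h(x)$. Both assertions of the Theorem follow from
\begin{equation}\label{goal}
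\langle\Lambda,f\rangle=2+O(n^{-1/4}).
\end{equation}

For $h:\mathbb Z\to\mathbb C$ let
\[
\hat h(\alpha)=\frac1N\sum_xh(x)e(-\alpha x),\qquad \|h\|_2^2=\frac1N\sum_x|h(x)|^2,\qquad \|h\|_*=N\int_0^1|\hat h| .
\]
If $\Psi$ is $1$-periodic, $h_\Psi$ is the function with Fourier transform $\Psi\hat h$. A function of $m$ consecutive digits is regarded as a function on $[0,2^m)$. Its transform and norms are normalized with $2^m$ in place of $N$.

Throughout, $D,T,Y$ are powers of $2$ and $q$ is odd. Denominators are written $d=Dq$, and $q\sim Y$ means $Y\le q<2Y$. A star on a sum restricts it to reduced residues, and $c_d$ is Ramanujan's sum.

Fix a smooth even function $0\le w\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $T_0$ be the least power of $2$ which is at least $N^\ve$. For $T\ge T_0$ put
\[
\Omega_{d,T}(\alpha)=\sum_{a\in\mathbb Z,\ (a,d)=1}w\Big(\frac NT\Big(\alpha-\frac ad\Big)\Big).
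\]
Let $\omega_{d,T}=\Omega_{d,T}-\Omega_{d,T/2}$ for $T>T_0$, and $\omega_{d,T_0}=\Omega_{d,T_0}$. The multiplier $\Omega_{d,T}$ acts as convolution with
\begin{equation}\label{kernel}
c_d(x)\,Z^{-1}\check w(x/Z),\qquad Z=N/T ,
\end{equation}
where $\check w$ is the inverse Fourier transform on $\mathbb R$. So if $h$ is supported in $[N/2,N)$, its image is negligible outside $[N/4,2N]$. Our major arcs are given by
\[
\Phi=\sum_{qdT\le N^{0.26}}\omega_{d,T}.
\]
The arcs around distinct fractions are disjoint, so $0\le\Phi\le1$.

Partition $\{0,\dots,n-1\}$ into $O(1/\ve)$ intervals of length at most $\ve n$, called blocks, with $\{n-1\}$ as one block. A \emph{product function} is a function $g$ supported in $[N/2,N)$ and of the form $\prod_Ig_I$ there, where $g_I$ depends only on the digits in the block $I$. By fixing the digits in one block, we can write $g$ as a sum of at most $N^\ve$ product functions, each bounded by $|g|$, which also factor at a given position. Hence, in proving bounds in terms of $\|g\|_2$, we may assume that $g$ factors at any $O(1)$ given positions.

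The following statement is proved in \S\S3--6.

\begin{prop}
Let $0\le u\le0.126$ and $v=0.361-u$. If $g$ is a product function with
\begin{equation}\label{hyp}
\|g\|_2^2\le N^u,\qquad \|g\|_*\le N^v,
\end{equation}
then $\langle\Lambda,g_{1-\Phi}\rangle\lesssim1$.
\end{prop}

To apply it we need a bound for the block factors $f_I$ of $f$, each normalized to have mean $1$.

\begin{lemma}\label{L1}
With $Q=2^{|I|}$ we have $\sum_{0\le k<Q}|\hat f_I(k/Q)|^{3/2}\le e^{|A\cap I|}$.
\end{lemma}

\begin{proof}
Let
\[
\sigma(\theta)=\sum_{k\in\mathbb Z}\Big|\frac{\sin\pi\theta}{\pi(k+\theta)}\Big|^{3/2},\qquad \sigma(0)=1 .
\]
We first show by majorization that $\sigma$ increases on $[0,\frac12]$. The numbers $p_k=\sin^2\pi\theta/(\pi(k+\theta))^2$ have sum $1$. Let $t_m$ be their sum with the $m$ largest omitted. For $m\ge1$ and $s=\frac12-\theta$,
\begin{align*}
\pi^2t_{2m-1}&=\sum_{k\ge m}\sin^2(\pi\theta)\,\frac{2(k^2+\theta^2)}{(k^2-\theta^2)^2},\\
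\pi^2t_{2m}&=\sum_{k\ge m}\cos^2(\pi s)\,\frac{2((k+\frac12)^2+s^2)}{((k+\frac12)^2-s^2)^2}.
\end{align*}
The terms of the first sum increase with $\theta$. So do those of the second, since their logarithmic derivatives in $s$ are at most $-2\pi^2s+3s$. Hence $\sum_k\min(p_k,t)=\min_{m\ge0}(mt+t_m)$ increases with $\theta$ for each $t>0$. The identity $p^{3/4}=\frac3{16}\int_0^\infty\min(p,t)t^{-5/4}dt$ now gives the claim.

Summing over the two solutions of $2\alpha\equiv\theta\pmod 1$, we obtain
\[
\sum_\alpha|\cos\pi\alpha|^{3/2}\sigma(\alpha)=\sigma(\theta),\qquad
\sum_\alpha\sigma(\alpha)\le\sigma(\theta)+\sigma(\tfrac12)\le e\,\sigma(\theta).
\]
The first relation is the duplication formula for the sine. In the second we used $\sigma\ge1$ and
\[
1+\sigma(\tfrac12)=1+2(2/\pi)^{3/2}(1-2^{-3/2})\zeta(\tfrac32)=2.7156\ldots<e .
\]
Number the positions of $I$ from $0$. Then $|\hat f_I(\alpha)|$ is the product of $|\cos\pi2^j\alpha|$ over the free positions $j$. Applying the first relation at each free position and the second at each prescribed one gives $\sum_k|\hat f_I(k/Q)|^{3/2}\sigma(k/Q)\le e^{|A\cap I|}\sigma(0)$.
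\end{proof}

For $I\ne\{n-1\}$, expand $f_I$ in additive characters modulo $Q$, and sort the nonzero coefficients into $O(n^2)$ dyadic classes by size. A class with $m$ coefficients of size about $t$ satisfies
\[
(mt^2)(mt)=(mt^{3/2})^2\ll e^{2|A\cap I|}.
\]
Each function $x\mapsto e(k\lfloor x/2^j\rfloor/Q)$ is a combination of characters $e(\alpha x)$ whose coefficients have absolute sum $O(n)$. Also $\|1_{[N/2,N)}\|_*\ll n$. Thus $f$ is a sum of $n^{O(1/\ve)}$ product functions $g$ with
\[
\|g\|_2^2\le2^r,\qquad \|g\|_2^2\,\|g\|_*\lesssim e^{2r}\lesssim N^{0.36068}.
\]
Consider $N^{0.0001}g$. If its $L^2$ norm is at least $1$, the Proposition applies to it. Otherwise the conclusion of the Proposition holds by Cauchy--Schwarz. Therefore
\begin{equation}\label{minor}
\langle\Lambda,f_{1-\Phi}\rangle\lesssim N^{-0.0001}.
\end{equation}

\section{Major Arcs Analysis (I)}

We show, along the lines of \cite{B2}, that
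\begin{equation}\label{major}
\langle\Lambda,f_\Phi\rangle=2+O(n^{-1/4}).
\end{equation}
Together with \eqref{minor} this gives \eqref{goal}.

For an interval $I$ of positions put $F_I(\alpha)=\prod_{j\in I\setminus A}|\cos\pi2^j\alpha|$. If $2\le Y\le N^{0.13}$ and $|I|\ge0.74n+2\log_2Y$, then uniformly in $\beta$
\begin{equation}\label{windows}
\sum_{q\sim Y}\ \sums_{a\bmod q}F_I\Big(\frac aq+\beta\Big)\ll Y^{0.34}.
\end{equation}
Indeed, $I$ contains $m\ge0.37n/\log_2Y$ disjoint intervals $I'$ of length $2\log_2Y$. For each of them the large sieve gives $\sum_{q,a}F_{I'}(a/q+\beta)^2\ll2^{|A\cap I'|}$. Cauchy--Schwarz, applied to the two intervals with the fewest prescribed digits, bounds the left side of \eqref{windows} by $O(2^{r/m})=O(Y^{0.34})$.

Write $\Phi=\sum_d\Omega_{d,T_d}$ and $Z=N/T_d$. For $(x,d)=1$ expand
\[
c_d(x-y)=\sum_{\chi\bmod d}\chi(x)\gamma_\chi(y).
\]
Here $\gamma_{\chi_0}=\mu(d)c_d/\varphi(d)$. In general, if $\chi'$ is the component of $\chi$ modulo $q$, then $\gamma_\chi(y)$ is the product of
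\[
\frac{\tau(\overline{\chi'})}{\varphi(q)}\sums_{a\bmod q}\chi'(a)e(-ay/q)
\]
and a function of $y \bmod D$ bounded by $2$. By \eqref{kernel},
\begin{equation}\label{split}
\langle\Lambda,f_\Phi\rangle=\sum_d\frac{\mu(d)}{\varphi(d)}\langle c_d,f\rangle+\sum_d\sum_{\chi\bmod d}\langle\gamma_\chi E_\chi,f\rangle+O(N^{-1/3}),
\end{equation}
where the error accounts for $(x,d)>1$, and
\[
E_\chi(y)=\frac1Z\sum_x\Lambda(x)\chi(x)\check w\Big(\frac{x-y}Z\Big)-1_{\chi=\chi_0}.
\]

In the first sum of \eqref{split}, the terms $d=1,2$ give $2$. For $q\ge3$ and $(a,q)=1$ we have $|\hat f(a/q)|\le(\cos\pi/q)^{n-r}\le e^{-n/q^2}$. We use this for $q\le n^{0.45}$, and \eqref{windows} for larger $q$. The terms with $q\ge3$ then contribute $O(n^{-1/4})$.

For the second sum, the explicit formula with a smooth weight gives, for $y\asymp N$ and $0\le k\le2$,
\[
Z^kE_\chi^{(k)}(y)\ll\Delta_\chi:=N^{-1/2}+\sum_{|\Im\rho|\le T_dN^\ve}N^{\Re\rho-1},
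\]
where $\rho$ runs over the nontrivial zeros of $L(s,\chi)$. We need two facts about these zeros. By \cite[Theorem 12.1]{Mo}, for $\frac12\le\sigma\le1$ and $X\ge3$,
\[
\sum_{\chi\bmod d}N(\sigma,X,\chi)\ll(dX)^{5(1-\sigma)/2}(\log dX)^{14}.
\]
By \cite[Theorem 2]{I}, and Vinogradov--Korobov for $\chi_0$, the zeros with $|\Im\rho|\le X$ satisfy
\[
1-\Re\rho\gg\big(\log2q+(\log dX\,\log\log dX)^{3/4}\big)^{-1},
\]
except possibly for one real zero of a real character.

Since $dT_d\le N^{0.26}$, the first fact gives
\[
\sum_{\chi\bmod d}\Delta_\chi\ll n^{15}N^{-\eta_d/3}+N^{-1/5},
\]
where $\eta_d$ is the least value of $1-\Re\rho$ that occurs. A real character modulo $d$ has conductor at most $8q$. So for $q\le n^{200}$ the second fact and Siegel's theorem give $\eta_d\gg n^{-4/5}$. These $d$ contribute $O(\exp(-n^{1/6}))$ to \eqref{split}.

Now let $q>n^{200}$, $q\sim Y$, and $I=[\log_2D,\log_2Z)$. Then $|I|\ge0.74n+2\log_2Y$. Write $y=y'+t$, where $t$ carries the digits in $I$. The function $t\mapsto E_\chi(y'+t)w(t/Z)$ has Fourier transform $O(\Delta_\chi Z(1+Z|\beta|)^{-2})$. Summing over $t$ first, we get
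\[
\langle\gamma_\chi E_\chi,f\rangle\ll\Delta_\chi\frac{\sqrt q}{\varphi(q)}\sums_{a\bmod q}\int_{\mathbb R}F_I\Big(\frac aq+\beta\Big)\frac{Z\,d\beta}{(1+Z|\beta|)^2}.
\]
For given $D$ and $Y$ there are $O(1)$ values of $Z$. By \eqref{windows}, the total is $\ll n^{16}\sum_{Y\gg n^{200}}Y^{-0.15}\ll n^{-1}$. This proves \eqref{major}.

\section{Major Arcs Analysis (II)}

From now on $g$, $u$, $v$ are as in the Proposition. We show that, for bilinear sums, $\Phi$ may be replaced by a larger system of arcs.

Given $D$, $T$ with $P=DT\le N$, put
\[
\mathcal A_h(q)=N\sum_{a\bmod Dq}\ \int_{|\beta|\le T/N}\Big|\hat h\Big(\frac a{Dq}+\beta\Big)\Big|\,d\beta .
\]
Let $\mathcal A^*_h(q)$ be the same sum restricted to $(a,q)=1$. Since $\mathcal A_h(q)=\sum_{q'\mid q}\mathcal A^*_h(q')$,
\begin{equation}\label{reduce}
\frac1Y\sum_{q\sim Y}\mathcal A_h(q)\ll\sum_{Y'\le Y}\frac1{Y'}\sum_{q\sim Y'}\mathcal A^*_h(q).
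\end{equation}

\begin{lemma}\label{L2}
With $z=Y(P/N)^{1/2}$,
\begin{align}
\max_{q\sim Y}\mathcal A_g(q)&\lesssim N^{u/2}P^{1/2}(1+z),\label{one}\\
\sum_{q\sim Y}\mathcal A^*_g(q)&\lesssim\min\big\{N^{u/2}P^{1/2}(1+Yz),\ N^v(1+z^2)\big\}.\label{all}
\end{align}
\end{lemma}

\begin{proof}
The fractions counted in \eqref{all} are $(4DY^2)^{-1}$-separated. So each point lies in $O(1+z^2)$ of the arcs, which gives the bound $N^v(1+z^2)$.

For the other bounds write $N=DL_1L_2T$, with powers of two $L_1\asymp L_2$. Factor $g$ into functions $g_0,g_1,g_2,g_3$ of lengths $D,L_1,L_2,T$, starting from the lowest digits. With $Z=N/T$,
\begin{equation}\label{four}
\hat g(\alpha)=\hat g_0(\alpha)\,\hat g_1(D\alpha)\,\hat g_2(DL_1\alpha)\,\hat g_3(Z\alpha).
\end{equation}
Take $\alpha=a/(Dq)+\beta$. The last three factors depend on $a$ only modulo $q$. By Cauchy--Schwarz and Parseval, the sum of $|\hat g_0|$ over the $D$ values of $a$ in one class is at most $D^{1/2}\|g_0\|_2$. Likewise $N\int|\hat g_3|\,d\beta\ll T^{1/2}\|g_3\|_2$.

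For $j=1,2$, the argument of $\hat g_j$ is within $1/L_j$ of a power of $2$ times $a/q$. The large sieve therefore bounds $\sum\sup_\beta|\hat g_j|^2$ by $O((1+Y/L_j)\|g_j\|_2^2)$ when the sum is over $a\bmod q$. It gives $O((1+Y^2/L_j)\|g_j\|_2^2)$ when the sum is over all reduced $a/q$ with $q\sim Y$. As $Y/L_j\asymp z$, Cauchy--Schwarz completes the proof.
\end{proof}

We say that $c$ \emph{splits at} $\lambda$ if it is a Dirichlet convolution $b_1*b_2$, where $b_1,b_2\lesssim1$ are supported on odd integers $m\asymp M=N^\lambda$ and $k\asymp K=N/M$ respectively. A \emph{system of type} $(\kappa,\kappa')$ is a sum $\Psi$ of distinct $\omega_{d,T}$ with two properties. It includes every pair with $qdT\le N^{2u}$, and all its pairs satisfy $dT\lesssim N^\kappa$ and $q\le N^{\kappa'}$.

\begin{lemma}\label{L3}
Let $c$ split at $\nu\in[\frac13,\frac12]$, and let $\Psi$ be a system of type $(\kappa,\kappa')$, where
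\begin{equation}\label{cond}
u+\kappa/2\le\nu,\qquad u+3\kappa/2\le1,\qquad\kappa+3\kappa'\le1 .
\end{equation}
Then $\langle c,g_{\Psi-\Phi}\rangle\lesssim1$.
\end{lemma}

\begin{proof}
We will show that if $Y^4P\lesssim N$, then
\begin{equation}\label{cell}
\Big(\sum_{q\sim Y}|\langle c,g_{\omega_{Dq,T}}\rangle|\Big)^2\lesssim\frac{N^u}{YP^{1/2}}\Big(1+\frac{PY}M\Big)\Big(1+\frac{PY}K\Big).
\end{equation}
This suffices. Indeed, $\Phi$ is a system of type $(0.26,0.13)$, which also satisfies \eqref{cond}. Every pair occurring in $\Psi-\Phi$ has $Y^2P\gg N^{2u}$ and $Y^4P\lesssim N$. So the right side of \eqref{cell} is
\[
\ll1+N^{u-\nu}(PY)^{1/2}+N^{u-1}(PY)^{3/2}\lesssim1 .
\]

The multiplier $\omega=\omega_{d,T}$ acts as convolution with $c_D(x)c_q(x)Z^{-1}\mathcal K(x/Z)$, where $\mathcal K$ is one of two fixed Schwartz functions. If $T>T_0$, the spectrum of $\mathcal K$ lies in $\frac12\le|\xi|\le2$. For $0\le t\le1$ we have the Fourier series
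\[
\mathcal K(s-t)=\sum_{j\in\mathbb Z}e(jt/4)\mathcal K_j(s),\qquad \mathcal K_j(s)=\frac14\int w(t)\mathcal K(s-t)e(-jt/4)\,dt .
\]
The spectrum of $\mathcal K_j$ lies in that of $\mathcal K$, and its Schwartz seminorms decay rapidly in $j$. With $g$ factored as in \eqref{four} and $\theta=a/q-j/(4Z)$, it follows that
\[
g_\omega(x)=\sum_j\sums_{a\bmod q}\hat g_1(D\theta)\hat g_2(DL_1\theta)\,U(x)\,e(ax/q)\,V(x),
\]
where
\begin{align*}
U(x)&=\frac1D\sum_{y<D}g_0(y)e(-\theta y)c_D(x-y),\\
V(x)&=\sum_{y<T}g_3(y)e(-aZy/q)\mathcal K_j(x/Z-y).
\end{align*}
The large sieve gives $\sum_{q,a}|\hat g_1\hat g_2|\ll(1+Yz)\|g_1\|_2\|g_2\|_2$, and $Yz\lesssim1$. So it is enough to prove
\begin{multline}\label{enough}
\frac1N\sum_{m,k}b_1(m)b_2(k)U(mk)e\Big(\frac{amk}q\Big)V(mk)\\
\lesssim\frac{\|g_0\|_2\|g_3\|_2}{q^{1/2}P^{1/4}}\Big(1+\frac{dT}M\Big)^{1/2}\Big(1+\frac{dT}K\Big)^{1/2},
\end{multline}
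where we suppress a factor decaying rapidly in $j$.

\emph{The low digits.} We claim that for every $\chi\bmod D$,
\begin{equation}\label{low}
\frac1D\sum_{x\bmod D}U(x)\chi(x)\ll D^{-1/4}\|g_0\|_2 .
\end{equation}
We may assume $D\ge4$. The sum vanishes for imprimitive $\chi$. For primitive $\chi$ it equals $D^{-1}\sum_yg_0(y)e(-\theta y)\chi(y)$. Let $S$ be the least power of $2$ with $S^2\ge D$. Write $y=y'+Sy''$ with $y'<S$ odd, and let $g_0$ factor accordingly. Then $\chi(y)=\chi(y')\chi(1+S\overline{y'}y'')$, and $t\mapsto\chi(1+St)$ is a faithful additive character modulo $D/S$. Cauchy--Schwarz in $y'$ and Parseval give \eqref{low}.

\emph{The high digits.} Fix $W\in C_c^\infty(0,\infty)$, equal to $1$ on $[\frac14,2]$ and on the range of $mk/N$. Then $V(Nx)W(x)=\frac1{2\pi}\int\tilde V(t)x^{it-1}dt$, where
\begin{align*}
\tilde V(t)&=\int V(Nx)W(x)x^{-it}dx\\
&=\int\mathcal K_j(s)\,\frac1T\sum_{T/2\le y<T}g_3(y)e\Big(-\frac{aZy}q\Big)W\Big(\frac{y+s}T\Big)\Big(\frac{y+s}T\Big)^{-it}ds .
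\end{align*}
This decays rapidly for $|t|>TN^\ve$. We claim that
\begin{equation}\label{high}
\tilde V(t)\lesssim T^{-1/4}\|g_3\|_2 .
\end{equation}
For $T\le N^{2\ve}$ this is trivial. For larger $T$, the function $V(Nx)$ has only frequencies of size $\asymp T$, so $\tilde V(t)$ is negligible unless $|t|\asymp T$. We may also assume $|s|\le T/4$, so that $W=1$.

Write $y=y'+Sy''$ with a power of two $S\asymp T^{1/2}$, and let $g_3$ factor accordingly. Cut the range of $y''$ into a large constant number of equal intervals, and apply Cauchy--Schwarz in $y'$. For $y_1''\ne y_2''$ in one interval, the phase
\[
y'\mapsto\frac t{2\pi}\log\frac{y'+Sy_1''+s}{y'+Sy_2''+s}
\]
has a monotone derivative. Its absolute value is at most $\frac12$ and is $\asymp|y_1''-y_2''|/S$. By the Kusmin--Landau inequality the sum over $y'$ is $O(S/|y_1''-y_2''|)$. The bilinear form in $y',y''$ thus has norm $O((S\log T)^{1/2})$, which gives \eqref{high}.

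\emph{Proof of \eqref{enough}.} Put
\[
B_1(x,t)=\frac dM\sum_{m\equiv x\ (d)}b_1(m)(m/M)^{it-1},
\]
and define $B_2$ in the same way from $b_2$ and $K$. The left side of \eqref{enough} equals
\[
\frac1{2\pi}\int\tilde V(t)\,\frac1{d^2}\sum_{x,y\bmod d}B_1(x,t)B_2(y,t)U(xy)e(axy/q)\,dt .
\]
Use the normalized counting measure on residues. The kernel $U(xy)$, on reduced residues modulo $D$, has operator norm $O(D^{-1/4}\|g_0\|_2)$ by \eqref{low}. The kernel $e(axy/q)$ modulo $q$ has norm $q^{-1/2}$. The kernel above is their tensor product. Finally, the numbers $\log m$ with $m$ in one class modulo $d$ are $\gg d/M$ apart. The mean value theorem for exponential sums therefore gives
\[
\int_{|t|\le TN^\ve}\frac1d\sum_{x\bmod d}|B_1(x,t)|^2dt\lesssim1+\frac{dT}M,
\]
and similarly for $B_2$. Now \eqref{enough} follows from \eqref{high} and Cauchy--Schwarz.
\end{proof}

\section{Further Estimates (I)}

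The first bilinear estimate uses only $\|g\|_2$. We shift the long variable so that just one window of digits of the product changes. After Cauchy--Schwarz, the terms belonging to different values of the short variable have almost disjoint spectra.

\begin{lemma}\label{L4}
Let $c$ split at $\lambda$, where $\max(2u,0.18)\le\lambda\le(1-3u)/2$. Then there is a system $\Psi$ of type $(3u+\lambda,u)$ such that $\langle c,g_{1-\Psi}\rangle\lesssim1$.
\end{lemma}

\begin{proof}
Put $R=N^u$. Let $J$ be the least power of $2$ with $J\ge R^2$, and $Q$ the largest power of $2$ with $JQ\le K$. Let $L=\lceil Q/M\rceil$. By hypothesis $L\gg R$, $LM\asymp Q$ and $M\gg J$.

For $1\le s\le R$, let $T_s$ be the least power of $2$ with $T_s\ge RN/(JQs)$. Put
\[
\psi(\theta)=\sum_{s\le R}\ \sum_{(a,s)=1}w\Big(\frac N{JT_s}\Big(\theta-\frac as\Big)\Big),\qquad\Psi(\alpha)=\psi(J\alpha).
\]
The arcs are disjoint, since $Q/R^2\gg M/R\ge N^{0.09}$. Moreover $\Psi$ is the sum of the $\Omega_{d,T_s}$ over those $d$ for which $s=d/(d,J)\le R$. These satisfy $q\le R$ and $dT_s\ll RJM$. If $qdT\le R^2$, then $D\le J$, $s=q\le R$ and $T\le T_s$. So $\Psi$ is a system of the stated type.

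Factor $g$ into functions $g_0,g_1,g_2$ of lengths $J$, $Q$, $N/(JQ)$. Extend $g_0$ periodically, and define $h_1$ on $\mathbb Z$ by $\hat h_1=(1-\psi)\hat g_1$. Then $\|h_1\|_2\le\|g_1\|_2$. The arcs of $\psi$ have width at least $1/Q$, so $h_1$ decays rapidly outside $[-QN^\ve,QN^\ve]$. We have
\[
g_{1-\Psi}(x)=g_0(x)\sum_yg_2(y)\,h_1(\lfloor x/J\rfloor-Qy).
\]
Replace $k$ by $k+J\ell$ and average over $0\le\ell<L$. Since $JL=o(K)$, we still have $k\asymp K$, and $\langle c,g_{1-\Psi}\rangle$ becomes
\[
\frac1N\sum_{y,m,k}g_2(y)b_1(m)g_0(mk)\,\frac1L\sum_\ell b_2(k+J\ell)\,h_1\big(\lfloor mk/J\rfloor+m\ell-Qy\big).
\]
Only terms with $|mk-JQy|\lesssim JQ$ matter. Cauchy--Schwarz in $(y,m,k)$ and the divisor bound give
\begin{equation}\label{cs}
|\langle c,g_{1-\Psi}\rangle|^2\lesssim\|g_0\|_2^2\|g_2\|_2^2\,\Sigma ,
\end{equation}
where
\begin{align*}
\Sigma&=\frac1{NL^2}\sum_{\ell,\ell'}\sum_{k}b_2(k+J\ell)\overline{b_2(k+J\ell')}\sum_mG_m(\lfloor mk/J\rfloor),\\
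G_m(t)&=\sum_{y\in\mathbb Z}h_1(t+m\ell-Qy)\,\overline{h_1(t+m\ell'-Qy)} .
\end{align*}
Here $m$ now runs over all integers in an interval $m\asymp M$. The function $G_m$ depends on $\ell,\ell'$ and has period $Q$. By \eqref{cs} it suffices to prove that $\Sigma\lesssim\|g_1\|_2^2/R$. Write $G_m$ as its mean value plus a remainder $G_m^0$.

\emph{The mean values.} Their contribution to $\Sigma$ is
\[
Q\int_0^1|\hat h_1(\theta)|^2\ \frac1N\sum_{k,m}\Big|\frac1L\sum_\ell b_2(k+J\ell)e(\theta m\ell)\Big|^2d\theta .
\]
By Dirichlet's theorem, $|\theta-a/s|\le R/(sQ)$ for a reduced fraction with $s\le Q/R$. If $\hat h_1(\theta)\ne0$, then $s>R$. Expanding the square and summing over $m$, the factor multiplying $|\hat h_1(\theta)|^2$ is
\[
\lesssim\frac1{ML}\sum_{|\ell|<L}\min\big(M,\|\ell\theta\|^{-1}\big)\lesssim\frac1s+\frac1M+\frac1L+\frac s{ML}\ll\frac1R .
\]
So the mean values contribute $\lesssim\|g_1\|_2^2/R$.

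\emph{The remainders with $\ell=\ell'$.} By the divisor bound applied to $x=m(k+J\ell)$,
\[
\frac1N\sum_{m,k}G_m(\lfloor mk/J\rfloor)\lesssim\frac1N\sum_{1\le x\ll N}\sum_y|h_1(\lfloor x/J\rfloor-Qy)|^2\ll\|g_1\|_2^2 .
\]
Also $G_m\ge0$ has mean $\|h_1\|_2^2$. These terms therefore contribute $\lesssim\|g_1\|_2^2/L$.

\emph{The remainders with $\ell\ne\ell'$.} Expand
\[
G_m^0(\lfloor x/J\rfloor)=\sum_{\substack{-JQ/2<\xi\le JQ/2\\ \xi\ne0}}\gamma_m(\xi)\,e\Big(\frac{\xi x}{JQ}\Big).
\]
Then $|\gamma_m(\xi)|\le|\hat G_m(\xi/Q)|\min(1,Q/|\xi|)$. Split $\xi$ into the ranges $X\le1+|\xi|/Q<2X$, for $X=1,2,4,\dots$. On one such range $\sum_\xi|\gamma_m(\xi)|^2\ll\|G_m\|_2^2/X$. The products $m\xi$ are nonzero and of size $O(XMQ)$. By the divisor bound, each class modulo $JQ$ contains $m\xi$ for $\lesssim XM/J$ pairs $(m,\xi)$. Parseval's identity in $k$ and Cauchy--Schwarz now yield
\begin{equation}\label{orth}
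\frac1{JQ}\sum_{k\bmod JQ}\Big|\frac1M\sum_mG_m^0(\lfloor mk/J\rfloor)\Big|^2\lesssim\frac1{JM}\sum_m\|G_m\|_2^2 .
\end{equation}
Next apply the divisor bound to $t'=m(\ell'-\ell)\neq 0$. This gives
\[
\frac1{L^2M}\sum_{\ell\ne\ell'}\sum_m\|G_m\|_2^2\lesssim\frac1{LMQ}\sum_{t,t'\in\mathbb Z}|h_1(t)h_1(t+t')|^2\ll\|g_1\|_2^4 .
\]
Since $JQ\le K$, Cauchy--Schwarz in $(k,\ell,\ell')$ and \eqref{orth} bound the contribution of these terms by $\lesssim J^{-1/2}\|g_1\|_2^2\le\|g_1\|_2^2/R$.
\end{proof}

\section{Further Estimates (II)}

The two remaining estimates use $\|g\|_*$ as well.

\begin{lemma}\label{L5}
Let $u\ge0.09$, and let $c$ split at $\lambda$, where $v+u/2\le\lambda\le1-2v$. Then there is a system $\Psi$ of type $(2v,0.14)$ such that $\langle c,g_{1-\Psi}\rangle\lesssim1$.
\end{lemma}

\begin{proof}
Note that $v\le0.271$. Put $R=N^{0.14}$ and
\[
\Psi=\sum_{d\le N^{2v},\ q\le R}\Omega_{d,T_d},
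\]
where now $T_d$ is the least power of $2$ with $T_d\ge T_0N^{2v}/d$. This is a system of the stated type. Its arcs may overlap. However, those with a given $D$ and $q\sim Y$ are disjoint, because $2v+0.14<1$. So $\Psi\ll n^2$, and $h=g_{1-\Psi}$ satisfies $|\hat h|\lesssim|\hat g|$.

Let $W\ge0$ be a Schwartz function with spectrum in $[-1,1]$, such that $W(k/K)\ge1$ on the support of $b_2$. By Cauchy--Schwarz,
\[
|\langle c,h\rangle|^2\lesssim\frac1{M^2K}\sum_{m_1,m_2\asymp M}\Big|\sum_kW(k/K)h(m_1k)\overline{h(m_2k)}\Big| .
\]
For each $m_1$ there are $\lesssim MN^{-u}$ values of $m_2$ with $\gcd(m_1,m_2)>N^u$. By the divisor bound these pairs contribute $\lesssim N^{-u}\|h\|_2^2\lesssim1$. (The value $h(0)$ is negligible.) By Poisson summation, the other pairs contribute
\begin{equation}\label{pairs}
\lesssim\frac{N^2}{M^2}\int_0^1\!\!\int_0^1|\hat h(\alpha_1)\hat h(\alpha_2)|\,\mathcal N(\alpha_1,\alpha_2)\,d\alpha_1d\alpha_2 ,
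\end{equation}
where $\mathcal N$ counts the pairs $m_1,m_2\asymp M$ with $\gcd(m_1,m_2)\le N^u$ and $\|m_1\alpha_1-m_2\alpha_2\|\le1/K$. We claim that
\begin{equation}\label{count}
\mathcal N\ll N^u+\frac{M^2}K+\frac{M^2}H,\qquad H=\min_{d\ge1}\big(d+N\|d\alpha_1\|+N\|d\alpha_2\|\big).
\end{equation}

Recall that if the lattice points of a symmetric convex body span the space, their number is $O(\text{volume}/\text{covolume})$. Consider the integer points $(m_1,m_2,a)$ of the body
\[
|m_1|,|m_2|\le CM,\qquad|m_1\alpha_1-m_2\alpha_2-a|\le1/K .
\]
If they span $\mathbb R^3$, there are $O(M^2/K)$ of them. If their projections $(m_1,m_2)$ are collinear, then $\mathcal N\le N^u$. Otherwise they lie in a plane $a_1m_1-a_2m_2=da$, with $d\ge1$ and $\gcd(a_1,a_2,d)=1$. Put $\beta_j=\alpha_j-a_j/d$. The projections then span $\mathbb R^2$, lie in a lattice of index $d$, and satisfy $|m_1\beta_1-m_2\beta_2|\le1/K$. They are thus confined to a convex region of area $O(M^2/(1+N|\beta_1|+N|\beta_2|))$, and their number is $O(M^2/H)$. This proves \eqref{count}.

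The first two terms of \eqref{count} contribute $\lesssim N^{2v}(N^{u-2\lambda}+N^{\lambda-1})\ll1$ to \eqref{pairs}. The third term contributes $\lesssim1$ on the set where $H>N^{2v}/4$.

On the remaining set let $d=Dq$ attain the minimum, with $q\sim Y$. Choose $T$ with $H/d\le T<2H/d$. Then $H\asymp PY$ and $2PY\le N^{2v}$. The pairs with given $D,T,Y$ contribute $\lesssim(PY)^{-1}\sum_{q\sim Y}\mathcal A_h(q)^2$. Put
\[
\zeta=\max(0,2v-\tfrac12)\le0.042,\qquad\text{so that}\qquad Y(P/N)^{1/2}\le N^\zeta .
\]
By \eqref{reduce} and \eqref{one}, it is enough to show that for each $Y'\le Y$
\begin{equation}\label{plane}
\mathcal E:=\frac{N^{u/2+\zeta}}{P^{1/2}Y'}\sum_{q\sim Y'}\mathcal A_h^*(q)\lesssim1 .
\end{equation}

Suppose first that $2Y'>R$, and put $z=Y'(P/N)^{1/2}\le N^\zeta$. By \eqref{all},
\[
\mathcal E\lesssim\min\Big\{N^{u+\zeta}\Big(\frac1{Y'}+z\Big),\ N^{u/2+v+\zeta-1/2}\Big(\frac1z+z\Big)\Big\}.
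\]
Since $u+\zeta\le0.132$, the first expression is $O(1)$ if $z\le N^{-u-\zeta}$. Otherwise the second is $O(N^{3u/2+v+2\zeta-1/2})$. This exponent equals $\max(u/2-0.139,\ 0.305-3.5u)$, which is negative.

Suppose now that $2Y'\le R$. Each point of the arcs in \eqref{plane} is within $T/N$ of a reduced fraction whose denominator $d'$ has odd part $\sim Y'$ and satisfies $d'T\le 2PY'\le N^{2v}$. At such a point $\Omega_{d',T_{d'}}=1$. So $\hat h$ vanishes there, unless the point also lies in the support of $\Omega_{d'',T_{d''}}$ for some $d''\ne d'$.

There are $O(\Delta d'd'')$ pairs of distinct fractions with denominators $d'$ and $d''$ at distance at most $\Delta$. Hence the intersection of the two sets of arcs has measure $O(d'T\,d''T_{d''}/N^2)$. There are $\lesssim Y'$ choices of $d'$ and $\lesssim R$ choices of $d''$. So the part of the arcs on which $\hat h\ne0$ has measure $\lesssim PY'^2RN^{2v-2}$. The arcs in \eqref{plane} are disjoint, since $PY'^2\le RN^{2v}$. Cauchy--Schwarz now gives
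\[
\sum_{q\sim Y'}\mathcal A_h^*(q)\lesssim N^{u/2}\big(PY'^2RN^{2v-1}\big)^{1/2}.
\]
Therefore $\mathcal E\lesssim N^{u+v+\zeta+0.07-0.5}\le N^{-0.027}$.
\end{proof}

\begin{lemma}\label{L6}
Let $c=b_1*b_2$ split at $\lambda\ge v$. Suppose that $b_1(m)=V(m/M)$ for odd $m$, where $V$ is smooth, supported in a fixed compact subset of $(0,\infty)$, and $V^{(j)}\ll_jn$ for all $j$. Then $\langle c,g_{1-\Phi}\rangle\lesssim1$.
\end{lemma}

\begin{proof}
Put $h=g_{1-\Phi}$, $D=2$ and $T=T_0$. By Poisson summation, $\sum_mb_1(m)e(\alpha mk)$ is negligible unless $\alpha$ is within $T_0/N$ of a multiple of $1/(2k)$. Hence, by \eqref{reduce},
\[
\langle c,h\rangle\lesssim\frac1K\sum_{k\asymp K,\ k\text{ odd}}\mathcal A_h(k)\ll\sum_{Y\ll K}\frac1Y\sum_{q\sim Y}\mathcal A^*_h(q).
\]
The terms with $Y\le N^{0.1}$ vanish, because $\Phi=1$ on the arcs concerned. By \eqref{all}, every other term is
\[
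\lesssim\min\big\{N^{u/2}(Y^{-1}+YN^{-1/2}),\ N^v(Y^{-1}+YN^{-1})\big\}.
\]
The first expression is $O(1)$ for $N^{0.1}\le Y\le N^{0.43}$. The second is $O(1)$ for $N^{0.43}\le Y\ll N^{1-v}$.
\end{proof}

\section{Conclusion of the Argument}

We now prove the Proposition. Heath-Brown's identity \cite[Proposition 13.3]{IK} states that, on $[1,2N]$,
\[
\Lambda=\sum_{j=1}^5(-1)^{j-1}\binom5j\big(\mu1_{[1,(2N)^{1/5}]}\big)^{*j}*1^{*(j-1)}*\log .
\]
We restrict all variables to odd values and insert smooth dyadic partitions of unity. It is then enough to show that
\begin{equation}\label{term}
\langle c,g_{1-\Phi}\rangle\lesssim1
\end{equation}
when $c$ is a convolution of at most ten factors, supported at sizes $\asymp N^{\lambda_j}$, with $\lambda_1\ge\lambda_2\ge\dots\ge0$ and $\sum\lambda_j=1$. A factor with $\lambda_j>0.21$ is smooth in the sense of Lemma \ref{L6}. Since $v\ge0.235$, that lemma gives \eqref{term} if $\lambda_1\ge v$. So assume $\lambda_1<v$.

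The function $c$ splits at every subsum of the $\lambda_j$. Let $\nu$ be the largest subsum not exceeding $\frac12$. Then
\begin{equation}\label{nu}
\nu\ge\tfrac13,\qquad\text{and}\qquad\nu\ge\tfrac25\quad\text{if }u\ge0.061 .
\end{equation}
Indeed, the first partial sum which is at least $\frac13$ is at most $\frac23$. If $u\ge0.061$, then $\lambda_1+\lambda_2\le\frac35$. Either this sum is at least $\frac25$, or all later terms are below $\frac15$. In both cases some partial sum lies in $[\frac25,\frac35]$.

Put $\lambda^*=\min(\frac13,\frac{2-11u}3)$. Lemmas \ref{L3} and \ref{L4} together give \eqref{term} if there is a subsum $\lambda$ with
\begin{equation}\label{first}
\max(2u,0.18)\le\lambda\le\lambda^*,\qquad u\le0.111,\qquad \tfrac52u+\tfrac16\le\nu .
\end{equation}
For these inequalities imply both $\lambda\le(1-3u)/2$ and \eqref{cond} with $(\kappa,\kappa')=(3u+\lambda,u)$.

\medskip
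\emph{Case 1: $u\le0.09$.} Here $\lambda^*=\frac13$, and the last condition in \eqref{first} follows from \eqref{nu}. So it suffices to find a subsum in $[\frac15,\frac13]$. Suppose there is none.

At most two of the $\lambda_j$ exceed $\frac13$, and they are below $0.361$. If there were two, the others would have sum in $[0.278,\frac13]$. So the sum $s$ of those $\lambda_j$ which are below $\frac15$ either equals $1$ or lies in $[0.639,\frac23)$.

Let $m$ be the number of $\lambda_j$ in $(\frac2{15},\frac15)$. Adding a term of size at most $\frac2{15}$ cannot carry a subsum across $[\frac15,\frac13]$. Hence all the terms of size at most $\frac2{15}$, together with any one of these $m$ terms, have sum below $\frac15$. It follows that $s<\max(m,1)/5$, and so $m\ge4$. Any two of the $m$ terms have sum above $\frac4{15}$, and therefore above $\frac13$. Thus $s>m/6$. But there is no integer $m$ with $5s<m<6s$ for the values of $s$ in question.

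\medskip
\emph{Case 2: $u\ge0.09$.} Put
\[
\lambda_-=v+\frac u2=0.361-\frac u2\le0.316,\qquad\lambda_+=1-2v=0.278+2u\ge0.458 .
\]
Since $\nu\ge\frac25$ and $v\le0.271$, the conditions \eqref{cond} hold for $(\kappa,\kappa')=(2v,0.14)$. So if some subsum lies in $[\lambda_-,\lambda_+]$, then Lemmas \ref{L3} and \ref{L5} give \eqref{term}.

Suppose that none does. Then $\lambda_+<\nu\le\frac12$. This forces $u<0.111$ and $\frac52u+\frac16<0.445<\nu$. By \eqref{first}, it now suffices to find a subsum in $[2u,\lambda^*]$.

For $0.09\le u<0.111$ we have $\lambda_1<v\le\lambda^*$, so we may assume $\lambda_1<2u$. Then $\lambda_1+\lambda_2<4u<\lambda_+$, and hence $\lambda_1+\lambda_2<\lambda_-$. Let $\lambda$ be the last partial sum below $\lambda_-$. The next partial sum exceeds $\lambda_+$ and is at most $\frac32\lambda$. Therefore
\[
2u\le\tfrac23\lambda_+<\lambda<\lambda_- .
\]
The inequality $\frac23\lambda_+<\lambda_-$ implies $u<0.096$, and for such $u$ we have $\lambda_-\le\lambda^*$. So $\lambda$ lies in $[2u,\lambda^*]$.

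\medskip
This proves \eqref{term} and the Proposition. Hence \eqref{minor} holds, and with \eqref{major} it gives \eqref{goal}. The Theorem follows. \qed

\end{document}
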